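\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cM}{\mathscr M}
\newcommand{\cJ}{\mathscr J}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cS}{\mathscr S}
\newcommand{\cG}{\mathscr G}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fp}{\mathfrak p}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\covol}{covol}

\begin{document}
\title{Linear growth of rational points on quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

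\begin{abstract}
We prove that every smooth complete intersection of two quadrics in $\PP^4_\QQ$ has $O(B^{1+\ve})$ rational points of height at most $B$ outside its lines. This is the exponent predicted by Batyrev and Manin. As a consequence, every smooth cubic surface with a line over $\QQ$ has $O(B^{4/3+\ve})$ such points.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset\PP^{n-1}_\QQ$ be a smooth complete intersection of two quadrics, with $n\ge5$, and let $H$ be the usual height. The conjectures of Batyrev and Manin \cite{BM} predict $O(B^{n-4+\ve})$ rational points of height at most $B$, once accumulating subvarieties are removed. For large $n$ the circle method gives an asymptotic formula. Munshi \cite{Mu} treated $n\ge11$, and Vishe \cite{V} reached $n\ge9$ over $\mathbb F_q(t)$ by a two-dimensional Kloosterman refinement. Over $\QQ$, Li, Rydin Myerson and Vishe \cite{LRV} obtained $n\ge10$, and Kim and Yeon \cite{KY} obtained $n\ge9$. Square-root cancellation alone cannot go further.

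This paper concerns the smallest case, $n=5$, in which $X$ is a quartic del Pezzo surface. Let $U\subset X$ be the complement of the sixteen lines, and put
\[
N(B)=\#\{x\in U(\QQ):H(x)\le B\}.
\]
The prediction $N(B)\ll B^{1+\ve}$ is often called the linear growth conjecture.

When $X$ contains a conic over $\QQ$, one can count points fibre by fibre. In this case Salberger proved linear growth (see \cite{BSJ}), and Browning and Sofos \cite{BS} found the exact order of magnitude. De la Bret\`eche and Browning \cite{BB} proved an asymptotic formula for one such surface. A typical $X$, however, has Picard rank one and contains no conic over $\QQ$. For arbitrary $X$ the best published bound is $O(B^{3/2+\ve})$, due to Salberger \cite{S2}. Glas and Hochfilzer \cite{GH} obtain $O(B^{5/4+\ve})$ from a conjecture on ranks of elliptic curves. For recent progress over function fields with a large field of constants, see \cite{DLTT,LG}.

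\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $X\subset\PP^4_\QQ$ be any smooth complete intersection of two quadrics. For every $\ve>0$ we have $N(B)\ll_{X,\ve}B^{1+\ve}$.
\end{theorem}

This is an upper bound only; we prove no lower bound or asymptotic formula. The theorem has an application in degree three.

\begin{theorem}\label{thm:cubic}
Let $S\subset\PP^3_\QQ$ be a smooth cubic surface containing a line defined over $\QQ$. Then $O_{S,\ve}(B^{4/3+\ve})$ rational points of height at most $B$ lie outside the lines of $S$.
\end{theorem}

Heath-Brown \cite{HB} proved this bound for surfaces with three coplanar rational lines. For arbitrary smooth cubic surfaces Salberger \cite{S1} has the exponent $12/7$.

Our main tool counts points on conics over algebras of large degree. We identify a vector bundle $\cM$ on $\PP^1_\QQ$ with its graded module of sections over $\QQ[s,t]$, and write $\cM_m=H^0(\cM(m))$. Let $\cB$ be a quaternion order on $\PP^1_\QQ$, that is, a vector bundle of algebras whose generic fibre is a quaternion algebra. Fix a homogeneous basis $b_1,\dots,b_4$, of degrees $d_1,\dots,d_4$, and put $\delta=\det(\Trd(b_i\bar b_j))$. If $z$ is a form or an element of $\cB_m$, then $|z|$ is the largest absolute value of its coefficients. The elements of $\cB_m$ with integer coefficients form a lattice $\cB_m(\ZZ)$. Fix $c\ge0$ with $H^1(\cB(c))=0$.

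Let $D$ be a primitive integral binary form of degree $k$, coprime to $\delta$. A \emph{$D$-ideal} is a sheaf of right ideals $J\subset\cB$ with the following two properties. It equals $\cB$ away from the zeros of $D$. At each zero $\fp$ it becomes $\operatorname{diag}(1,D)M_2(O_\fp)$ under some isomorphism $\cB_\fp\cong M_2(O_\fp)$ over the completed local ring. The space $J_{k+c}/D\cB_c$ then has dimension $2k$. Define
\[
Z(J)=\min\prod_{i=1}^{2k}\max\{1,|z_i|/|D|\},
\]
the minimum being over $z_1,\dots,z_{2k}\in J_{k+c}\cap\cB_{k+c}(\ZZ)$ which give a basis of this space.

\begin{theorem}\label{thm:ideals}
There is a constant $C$, depending only on $\cB$ and $c$, with the following property. If $k\ge1$, $|D|=T$ and $Z\ge2$, then the number of $D$-ideals with $Z(J)\le Z$ is
\[
\ll_{\cB,c,k} Z\,T^{k+C}(\log ZT)^{O_k(1)}.
\]
\end{theorem}

The form $D$ may be reducible and may have repeated factors. It is essential that $C$ does not depend on $k$.

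Here is how Theorem \ref{thm:main} follows. Blowing up one rational point of $X$ gives a conic bundle, and hence a quaternion order. Almost every other rational point determines a right ideal. The elements of large degree $m$ in this ideal form a lattice, and we take a shortest vector. Its reduced norm produces a form $D$, of degree $k\approx2m$ and height $T$ at most about $B^{1/(2k)}$, together with a $D$-ideal from which the point can be recovered. There are about $T^{k+1}$ forms, and each has at most about $T^{k-1}$ Arakelov ideal classes. This makes $T^{2k}\approx B$ classes in all. The minimality of the vector prevents many points from sharing a class. Every loss is $T^{O(1)}=B^{O(1/k)}$, so it remains to take $k$ large. The argument needs a division algebra, and Section \ref{sec:split} treats the remaining surfaces directly.

Several ideas are borrowed. Closed points of large degree on this conic bundle were used by Salberger and Skorobogatov \cite{SS} to study weak approximation. We were guided by the description of $X$ as a moduli space of parabolic bundles (see \cite{Ca}), and by Donaldson's use of a section of a high twist to bound the dimension of moduli of bundles on a surface \cite{Do}. The passage between ideals is Legendre's reduction step for conics, performed over $\QQ[s,t]$. Lemma \ref{lem:local} is a relative of known bounds for orbital integrals (see \cite{Y}).

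\section{Auxiliary results}

\subsection{Notation}
The letter $v$ denotes a place of $\QQ$, and $\|\cdot\|_v$ is the maximum norm of a coefficient vector. Implied constants may depend on $X$, $\cB$, $c$, $\ve$, $k$ and the integer $N_0$ of Section \ref{sec:nonsplit}. The letter $C$ denotes constants which are independent of $k$ and $N_0$.

We write $A\ll_vA'$ if $A\le c_vA'$, where $c_v=1$ for all $v$ outside a fixed finite set. Such estimates may be multiplied over all $v$. Likewise $C_v$ denotes a scalar in $\QQ_v^\times$ which equals $1$ outside a fixed finite set. We often use the Gauss--Gelfond estimate $\|fg\|_v\asymp_v\|f\|_v\|g\|_v$ for polynomials of bounded degree.

\subsection{A local integral}
Let $D_v\in\QQ_v[u]$ be monic of degree $k$, with $\|D_v\|_v\ll_v1$, and let $L_v=\QQ_v[u]/(D_v)$. The basis $1,u,\dots,u^{k-1}$ gives $L_v$ a maximum norm, with unit ball $O_v$, and a Haar measure $\mu_v$. It also gives the dual space a measure $d\chi$. For a linear functional $\chi$ on $L_v$ put
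\[
\|f\|_\chi=\max\Big\{\|f\|_v,\ \sup_{b\in O_v}|\chi(fb)|_v\Big\},\qquad V(\chi)=\mu_v\{f:\|f\|_\chi\le1\}.
\]

\begin{lemma}\label{lem:local}
Let $I_v=\int V(\chi)^2d\chi$. Then $I_\infty\ll1$ and $I_p\le1+O(1/p)$, uniformly in $D_v$.
\end{lemma}

\begin{proof}
For $0\le j<k$ let $h_j$ be the least value of $\|P\|_\chi$ on monic polynomials of degree $j$. Then $h_j\ge1$. Since $\|uf\|_\chi\ll_v\|f\|_\chi$, we have $h_{j+1}\ll_vh_j$. Call a tuple $\mathbf P=(P_0,\dots,P_{k-1})$ \emph{adapted} to $\chi$ if $P_j$ is monic of degree $j$ and $\|P_j\|_\chi\le h_j$. For $v=\infty$ we ask only that $\|P_j\|_\chi\le kh_j$. Removing top terms one at a time shows that
\begin{equation}\label{eq:orth}
\Big\|\sum a_jP_j\Big\|_\chi\asymp_v\max_j|a_j|_vh_j
\end{equation}
for adapted $\mathbf P$. Hence $V(\chi)\ll\prod h_j^{-1}$. Moreover, the adapted tuples have measure $\gg\prod_{i<j}h_j/h_i$.

Fix the $h_j$, up to a factor $2$ if $v=\infty$. We bound the measure of the pairs $(\chi,\mathbf P)$ with $\mathbf P$ adapted to $\chi$. Given $\mathbf P$, the conditions $|\chi(P_j)|_v\ll_vh_j$ confine $\chi$ to a set of measure $\ll\prod h_j$. For $j\le k-2$, \eqref{eq:orth} gives
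\[
P_{j+1}=uP_j+\sum_{i\le j}a_{ij}P_i,\qquad|a_{ij}|_v\ll_vh_j/h_i.
\]
The map $(a_{ij})\mapsto\mathbf P$ preserves measure. So the functionals $\chi$ with the given $h_j$ have measure
\[
\ll\prod_jh_j\prod_{j\le k-2}(h_j/h_{j+1})^{j+1}=h_{k-1}^{-k}\prod_jh_j^2,
\]
and they contribute $O(h_{k-1}^{-k})$ to $I_v$.

We can save more if $\varrho=h_{j+1}/h_j<1$ for some $j$. Rescale the $P_i$ to have norm $\asymp_v1$. The matrix of multiplication by $u$ then has entries $\ll_v1$, and its characteristic polynomial is $D_v$. Replace the subdiagonal entry of size $\asymp_v\varrho$ by zero. The new matrix is block triangular, and one block has characteristic polynomial $P_{j+1}$. Thus every root $\alpha$ of $P_{j+1}$ has $|D_v(\alpha)|_v\ll_v\varrho$, and lies at distance $\ll_v\varrho^{1/k}$ from a root of $D_v$. The sum of the roots of $P_{j+1}$ is that of $P_j$ minus $a_{jj}$. Given $P_j$, this confines $a_{jj}$ to $O(1)$ discs of radius $\ll_v\varrho^{1/k}$. We save a factor $\varrho^{1/k}$. For $v=p$ we also save a factor $1/p$, since a disc of radius less than $1$ meets $\QQ_p$ in measure at most $1/p$.

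Let $M$ be the largest of $h_{k-1}$ and the ratios $h_j/h_{j+1}$. The contribution is therefore $O(M^{-1/k})$, which can be summed over all choices of the $h_j$. For all but finitely many $p$, the case $M=1$ corresponds to integral $\chi$ and contributes $1$. The other cases contribute $\ll\sum_{e\ge1}(e+1)^k\min\{p^{-1},p^{-e/k}\}\ll1/p$.
\end{proof}

\section{Proof of Theorem \ref{thm:ideals}}

Put $Y=ZT$. Let $L$ be the coordinate ring of the subscheme $D=0$ of $\PP^1$. Write $L_v=L\otimes\QQ_v$, let $\Nm$ be the norm from $L_v$ to $\QQ_v$, and let $\cB_L$ be the restriction of $\cB$ to this subscheme. We assume that at least one ideal is being counted.

\subsection{Local coordinates}
For each $v$ choose $j_v\in\{0,\dots,k\}$ maximising $|D(1,j_v)|_v$. We take $j_p=j_\infty$ if $p\nmid D(1,j_\infty)$. By interpolation, $|D(1,j_v)|_v\asymp_v\|D\|_v$. Put $t_v=t-j_vs$ and $u_v=s/t_v$. Then $L_v=\QQ_v[u_v]/(D_v)$, where $D_v=D/(D(1,j_v)t_v^k)$ is as in Lemma \ref{lem:local}. This defines $O_v$ and $\mu_v$. Put
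\[
\fB_v=\sum_iO_v\,b_i/t_v^{d_i},\qquad\delta_v=\delta/t_v^{\deg\delta}.
\]
We have $\fB_v\fB_v\subset C_v\fB_v$. Since $\Nm(t_\infty/t_v)=D(1,j_\infty)/D(1,j_v)$, the product formula gives
\begin{equation}\label{eq:prod}
\prod_v|\Nm(t_\infty/t_v)|_v\asymp T^{-1},\qquad\prod_v|\Nm\delta_v|_v\asymp T^{-\deg\delta}.
\end{equation}

Use the bases $u_\infty^j$ and $b_i/t_\infty^{d_i}$. Call an element of $L$ or $\cB_L$ \emph{moderate} if its rational coordinates have height $Y^{O(1)}$. Sums, products and inverses of boundedly many moderate elements are moderate.

Let $J$ be counted, with its elements $z_i$. Then $|z_i|\le Y$, and $\Trd$ maps $J/D\cB$ onto $L$. Some bounded integral combination $z$ of the $z_i/t_\infty^{k+c}$ therefore has invertible trace. The element $z/\Trd z$ is a moderate idempotent generating $J/D\cB$. From one such idempotent $e$, choose moderate elements of $e\cB_L(1-e)$ and $(1-e)\cB_Le$ whose product is $e$. This gives an isomorphism $\cB_L\cong M_2(L)$ which is moderate in both directions, and which we now fix. For every counted $J$ there are then a moderate column $\sigma_J\in L^2$ and a moderate row $\tau_J$ such that
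\[
\tau_J\sigma_J=1,\qquad J/D\cB=\{\sigma_J\tau:\tau\text{ a row over }L\}.
\]

Let $\cS$ consist of $\infty$ and all primes $p\le Y^{A}$, with $A\ll1$ large enough. We may assume that $D(1,j_\infty)$, $\Nm\delta_\infty$ and the discriminant of the squarefree part of $D_\infty$ are $\cS$-units. We may also assume that all $\sigma_J,\tau_J$ have entries in the ring $O$ generated by $u_\infty$ and the $\cS$-integers, and that $\fB_p=M_2(O_p)$ for $p\notin\cS$.

Put $L_\cS=\prod_{v\in\cS}L_v$ and $\mu=\prod_{v\in\cS}\mu_v$. We also write $\mu$ for the measures on rows and columns. The elements $(t_v/t_\infty)^{k-1}u_v^j$, for $0\le j<k$, form a unimodular integral transform of the $u_\infty^j$. By \eqref{eq:prod} it follows that
\begin{equation}\label{eq:covolO}
\mu(L_\cS/O)\asymp T^{k-1}.
\end{equation}
For a column $\sigma$ and a row $\tau$ define
\[
\Gamma_v(\tau)=\{\sigma:\sigma\tau\in\fB_v\},\qquad\Gamma'_v(\sigma)=\{\tau:\sigma\tau\in\fB_v\}.
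\]
Let $\Gamma(\tau)$ and $\Gamma'(\sigma)$ be their products over $v\in\cS$. Finally, let $\cG\subset O^2$ be the set of all $\gamma\sigma_J$, with $\gamma\in O^\times$ and $J$ counted.

\subsection{A multiplicity bound}

\begin{lemma}\label{lem:mult}
Let $\sigma\in\cG$, and let $\tau\in\Gamma'(\sigma)$ be a row whose entries generate $L_\cS$. Then
\[
\#(O^2\cap\Gamma(\tau))\ll ZT^C\mu(\Gamma(\tau))\,\mu(\Gamma'(\sigma)).
\]
\end{lemma}

\begin{proof}
Put $\gamma_v=(t_\infty/t_v)^{c+2}\in C_vO_v$ and $W=\prod_{v\in\cS}\gamma_v\fB_v\sigma$. Since $\gamma_v\fB_v\sigma\subset C_v\Gamma_v(\tau)$, we can cover $\Gamma(\tau)$ by $O(\mu(\Gamma(\tau))/\mu(W))$ translates of $W$. It suffices to prove that
\begin{equation}\label{eq:two}
\#(O^2\cap(W-W))\ll Z,\qquad\mu(W)\mu(\Gamma'(\sigma))\gg T^{-C}.
\end{equation}

For $f\in L_v$ let $\rho_v(f)$ be the coefficient of $u_v^{k-1}$. For $f\in L$ let $\rho(f)$ be the sum of the residues of $ft_\infty^{k-2}(t\,ds-s\,dt)/D$ at the zeros of $D$. As $t\,ds-s\,dt=t_v^2du_v$, we have
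\[
\rho\big((t_v/t_\infty)^{k-2}f\big)=\rho_v(f)/D(1,j_v).
\]
The pairing $\rho_v(fg)$ has an anti-triangular matrix, with ones on the anti-diagonal and entries $\ll_v1$. In particular $\rho(fg)$ is non-degenerate.

Write $z_i/t_\infty^{k+c}=\sigma\tau_i$. The $\tau_i$ form a $\QQ$-basis of the rows, so the $2k$ functionals $\phi_i(\sigma')=\rho(\tau_i\sigma')$ are independent. Let $\sigma'\in O^2\cap(W-W)$. At every $v$, including those outside $\cS$, we have $\sigma'=\gamma_vb\sigma$ with $b\in C_v\fB_v$. Then
\[
\tau_i\sigma'=(t_v/t_\infty)^{k-2}\Trd(bz_i/t_v^{k+c}),\qquad\text{so}\qquad|\phi_i(\sigma')|_v\ll_v\|z_i\|_v/\|D\|_v.
\]
Thus $\phi_i(\sigma')$ has bounded denominator and size $O(|z_i|/T)$. This proves the first part of \eqref{eq:two}.

Let $W_v^\circ$ be the polar of $\fB_v\sigma$ for the pairing $\rho_v(\tau'\sigma')$. By duality of lattices, or by Mahler's inequality at $\infty$, we have $\mu_v(\fB_v\sigma)\mu_v(W_v^\circ)\gg_v1$. If $\tau'\in W_v^\circ$, then $\Trd(\sigma\tau'\bar b_j/t_v^{d_j})\in C_vO_v$ for all $j$. Cramer's rule gives $\delta_v\sigma\tau'\in C_v\fB_v$. Hence
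\[
\mu_v(\fB_v\sigma)\,\mu_v(\Gamma_v'(\sigma))\gg_v|\Nm\delta_v|_v^2.
\]
By \eqref{eq:prod}, the second part of \eqref{eq:two} holds with $C=2c+4+2\deg\delta$.
\end{proof}

\subsection{A local density}

\begin{lemma}\label{lem:cone}
Let $\omega_v$ be the measure of the set of $(x,y_1,y_2)\in L_v^3$ with $\binom1x(y_1,y_2)\in\fB_v$. Then $\omega_v\ll_vI_v$.
\end{lemma}

\begin{proof}
Give $M_2(L_v)$ the measure $dz$ defined by the matrix entries. Off a null set we may use the coordinates $y_1=z_{11}$, $y_2=z_{12}$, $x=z_{21}/z_{11}$ and $\det z$. In these coordinates $dz=dx\,dy_1\,dy_2\,d(\det z)$.

For $v=p$ let $\Phi$ be the characteristic function of $\fB_p$. For $v=\infty$ let $\Phi\ge0$ be a fixed smooth compactly supported majorant of this function, in the coordinates defining $\fB_\infty$. Insert a non-negative approximate identity in the variable $\det z$. Fatou's lemma and Fourier inversion give
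\[
\omega_v\le\int|G(\chi)|\,d\chi,\qquad G(\chi)=\int\Phi(z)\psi_v(\chi(\det z))\,dz,
\]
where $\psi_v$ is the standard additive character. By differencing,
\[
|G(\chi)|^2\le\int\Big|\int\Phi(z+h)\Phi(z)\psi_v\big(\chi(\Trd(h\bar z))\big)dz\Big|\,dh.
\]
Put $\xi_j=\Trd(h\bar b_j/t_v^{d_j})$. The matrix units have Gram determinant $1$ for the pairing $\Trd(h\bar z)$. So $\fB_v$ has measure $\asymp_v|\Nm\delta_v|_v^{1/2}$, and $dh=|\Nm\delta_v|_v^{-1/2}d\xi_1\cdots d\xi_4$.

For $v=p$ the inner integral vanishes unless $\|\xi_j\|_\chi\ll_v1$ for all $j$. For $v=\infty$, integration by parts shows that it is $\ll|\Nm\delta_v|_v^{1/2}\prod_j(1+\|\xi_j\|_\chi)^{-k-1}$. In both cases $|G(\chi)|^2\ll_vV(\chi)^4$, as required.
\end{proof}

\subsection{Unfolding}
Let $K_1,K_2,\dots$ be the residue fields of $L$. For an element, row or column $\tau$ over $L_\cS$, put $h_i(\tau)=\prod_w\|\tau\|_w$. Here $w$ runs over the places of $K_i$ above $\cS$, normalised to satisfy the product formula. Let $\Omega$ be the set of rows with $Y^{-A'}\le h_i(\tau)\le Y^{A'}$ for all $i$. It is invariant under $O^\times$, and the entries of each $\tau\in\Omega$ generate $L_\cS$. We claim that, for a suitable $A'\ll1$,
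\begin{equation}\label{eq:prop}
\mu(\Gamma'(\sigma_J)\cap\Omega)\gg(\log Y)^{-k}\mu(\Gamma'(\sigma_J)).
\end{equation}

If $\tau\in\Gamma'(\sigma_J)$, then $\tau=\tau_J(\sigma_J\tau)$ shows that $h_i(\tau)\le Y^{O(1)}$. Next, $\Nm(\tau\sigma_J)$ is a polynomial of degree $k$ in $\tau$. Let $M_v$ be its maximum absolute value on $\Gamma'_v(\sigma_J)$. Evaluating at multiples of $\tau_J$ gives $\prod_{v\in\cS}M_v\ge Y^{-O(1)}$. For $p>k$, reduction modulo $p$ shows that the maximum is attained on a proportion at least $1-k/p$ of $\Gamma_p'(\sigma_J)$. At the other places, compactness shows that the value is $\gg M_v$ on at least half of the set. Hence $\prod_{v\in\cS}|\Nm(\tau\sigma_J)|_v\ge Y^{-O(1)}$ on a proportion $\gg(\log Y)^{-k}$ of $\Gamma'(\sigma_J)$. This product is bounded by a constant times a product of positive powers of the $h_i(\tau)h_i(\sigma_J)$. So $h_i(\tau)\ge Y^{-O(1)}$ for all $i$, and \eqref{eq:prop} follows.

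Let $\mathcal N$ be the number of counted ideals. By \eqref{eq:prop} and Lemma \ref{lem:mult},
\begin{align*}
\frac{\mathcal N}{(\log Y)^k}\ll\sum_J\frac{\mu(\Gamma'(\sigma_J)\cap\Omega)}{\mu(\Gamma'(\sigma_J))}
&=\int_{\Omega/O^\times}\sum_{\sigma\in\cG\cap\Gamma(\tau)}\frac{d\tau}{\mu(\Gamma'(\sigma))}\\
&\ll ZT^C\int_{\Omega/O^\times}\mu(\Gamma(\tau))\,d\tau.
\end{align*}
In the last integral substitute $\sigma=\alpha\binom1x$ and $\tau=\alpha^{-1}(y_1,y_2)$. Then $d\sigma\,d\tau=d^\times\alpha\,dx\,dy_1\,dy_2$, where $d^\times\alpha=d\mu(\alpha)/|\Nm\alpha|$. The conditions $\sigma\tau\in\fB_v$ do not involve $\alpha$. The condition $\tau\in\Omega$ confines each $\log h_i(\alpha)$ to an interval of length $O(\log Y)$.

We claim that these $\alpha$ have measure $\ll T^{k-1}(\log Y)^{O(1)}$ in $L_\cS^\times/O^\times$. By \eqref{eq:covolO} we may remove the factor $T^{k-1}$ and normalise $\mu(L_\cS/O)=1$. Let $\mathfrak n$ be the nilradical of $L$. The logarithm identifies $1+\mathfrak n$ with $\mathfrak n$, preserving measure and $O$-points, so this subgroup contributes a factor $1$. The image of $O$ in $\prod K_i$ is the full ring of $\cS$-integers. For $K_i$, an interval of length $1$ has measure at most $\operatorname{Res}_{z=1}\zeta_{K_i}(z)$, by Tate's computation of the volume of the norm one id\`ele class group \cite{Ta}. Landau's bound for this residue is $\ll(\log2|\operatorname{disc}K_i|)^{k-1}\ll(\log Y)^{k-1}$. The claim follows.

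Lemmas \ref{lem:local} and \ref{lem:cone} give $\prod_{v\in\cS}\omega_v\ll(\log Y)^{O(1)}$. Hence $\mathcal N\ll ZT^{k+C}(\log Y)^{O(1)}$, which proves Theorem \ref{thm:ideals}.\qed

\section{Background on a pair of quadrics}\label{sec:back}

\subsection{The conic bundle}
We may assume that $U(\QQ)\ne\emptyset$. A linear change of variables alters $H$ by a bounded factor. So we may suppose that $(1:0:0:0:0)\in U$, and that $X$ is given by
\[
x_0x_1=G_1(x_1,\dots,x_4),\qquad x_0x_2=G_2(x_1,\dots,x_4),
\]
where the $G_i$ have even integer coefficients. The blow-up of this point is the smooth cubic surface $S:x_2G_1=x_1G_2$. Its exceptional curve is the line $E:x_1=x_2=0$. Since the point lies on no line of $X$, the binary forms $G_i(0,0,x_3,x_4)$ have no common zero.

Put $\xi=(sw_1,tw_1,w_2,w_3)$. The conic bundle $\pi:S\to\PP^1$ is given by
\[
q(w)=tG_1(\xi)-sG_2(\xi)=w^{\mathsf T}Mw=0.
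\]
The entry $M_{11}$ has degree $3$ in $s,t$, the entries $M_{12},M_{13}$ have degree $2$, and $M_{22},M_{23},M_{33}$ have degree $1$. The quintic $\Delta=\det M$ is proportional to the discriminant of the pencil defining $X$, so it is squarefree.

Represent a point $P\in(S\setminus E)(\QQ)$ by primitive integer vectors $(s_0,t_0)$ and $w$, with $w_1\ne0$. Put
\[
D_P=t_0s-s_0t,\qquad T_P=|D_P|,\qquad H_S(P)=\max\{T_P|w_1|,|w_2|,|w_3|\}=|\xi|.
\]
There is an integer $w_0$ with $G_1(\xi)=w_0s_0$ and $G_2(\xi)=w_0t_0$. The image of $P$ in $X$ is $x=(w_0:w_1\xi)$. As the binary forms above have no common zero, $\gcd(w_0,w_1)\ll1$. For the same reason, $|w_0|\gg H_S(P)^2/T_P$ when $T_P|w_1|/H_S(P)$ is small. Hence
\begin{equation}\label{eq:height}
H(x)\asymp H_S(P)^2/T_P\ge H_S(P).
\end{equation}

\subsection{The quaternion order}
Let $\cA$ be the even Clifford algebra of $q$. If $f_1,f_2,f_3$ is the standard basis, then $\cA$ has the basis
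\[
1,\qquad e_1=f_2\wedge f_3,\qquad e_2=f_3\wedge f_1,\qquad e_3=f_1\wedge f_2,
\]
of degrees $0,1,2,2$. Here $f\wedge f'=\frac12(ff'-f'f)$. It is a quaternion order of degree $-5$, and is Azumaya away from $\Delta=0$.

At a geometric point $(s:t;w)$ of $S$, consider the right ideal of elements $a=a_0+\sum a_ie_i$ in the fibre of $\cA$ with $wa=0$. With $\mathbf a=(a_1,a_2,a_3)$, this condition reads
\begin{equation}\label{eq:skew}
-w\cdot\mathbf a=0,\qquad a_0w+\mathbf a\times Mw=0.
\end{equation}
The matrix of this system is skew-symmetric. Its entries are $\pm w_i$ in position $(0,i)$, and $\pm(Mw)_i$ in the complementary position. It is non-zero and has Pfaffian $\pm q(w)=0$. So it has rank two, and its entries are the Pl\"ucker coordinates of its row space. The solutions form a rank two subbundle $\cJ\subset\pi^*\cA$. Put $\cQ=\pi^*\cA/\cJ$.

Let $P\in(S\setminus E)(\QQ)$ lie in a smooth fibre. Let $J_P\subset\cA$ be the sheaf of sections whose value at $\pi(P)$ lies in $\cJ_P$. It is a $D_P$-ideal, and it determines $P$. We have $\cA_1=\langle s,t,e_1\rangle$ and $w_1\ne0$, so \eqref{eq:skew} gives
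\begin{equation}\label{eq:J1}
(J_P)_1=\QQ D_P.
\end{equation}

Let $\theta$ be a closed point of $\Delta=0$, with primitive equation $\Delta_\theta$. Over the completed local ring $O_\theta$, the form $q$ can be diagonalised with two unit entries and one uniformiser. Hence $\cA_\theta$ is generated by anticommuting elements $\iota$ and $\Pi$, where $\iota^2$ is a unit and $\Pi^2=\varpi$ is a uniformiser. We call $\theta$ \emph{split} if $\iota^2$ is a square. Equivalently, both components of the fibre are defined over the residue field.

If $\theta$ is not split, then $\cA_\theta$ is the maximal order of a division algebra, with prime element $\Pi$. If $\theta$ is split, we may take
\[
\cA_\theta=\begin{pmatrix}O_\theta&O_\theta\\\varpi O_\theta&O_\theta\end{pmatrix},\qquad\Pi=\begin{pmatrix}0&1\\\varpi&0\end{pmatrix}.
\]
In both cases $\cA_\theta$ is hereditary and is normalised by $\Pi$.

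Let $\cB\supset\cA$ be the order which equals $M_2(O_\theta)$ at each split $\theta$, and equals $\cA$ elsewhere. Its form $\delta$ vanishes only at the non-split points. For $\n=(n_\theta)$ with $0\le n_\theta\le3$, let $\cM^\n\subset\cB$ equal $\Pi^{n_\theta}\cB_\theta$ at each $\theta$, and equal $\cB$ elsewhere. It is a left $\cA$-module and a right ideal of $\cB$. Put $\Delta_\n=\prod\Delta_\theta^{n_\theta}$ and $\one=(1,\dots,1)$. Fix $c\ge2$ such that $H^1(\cB(c))=0$ and every $\cM^\n(c)$ is globally generated.

\subsection{Covolumes}
Let $\Lambda(\n,m)=(J_P\cM^\n)_m\cap\cB_m(\ZZ)$. For $m\ge c$ this lattice has rank $\deg\cM^\n+4m+2$.

\begin{lemma}\label{lem:covol}
There are height functions $H_\n$ on $S$ with the following properties. If $m\ge c$ and $\Lambda(\n,m)$ has rank $r$, then
\[
\covol\Lambda(\n,m)\asymp_m H_\n(P)^{1/2}T_P^{r/2}.
\]
If all $n_\theta\le2$, then $H_\n(P)H_{\n+\one}(P)\asymp H(x)^2$.
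\end{lemma}

\begin{proof}
Let $\cM$ be $\cA$ or one of the $\cM^\n$. It is locally projective over $\cA$, so $\cQ\otimes_\cA\cM$ is a vector bundle of rank two on $S$. The space $(J_P\cM)_m$ is the kernel of the surjection from $\cM_m$ to the fibre of $\cQ\otimes_\cA\cM(m)$ at $P$. The covolume of its lattice of integer points is its height in the Grassmannian. Let $F$ be the class of a fibre of $\pi$, and put
\[
\kappa(\cM)=2c_1(\cQ\otimes_\cA\cM)-(\deg\cM+2)F.
\]
By functoriality of heights, the covolume is $\asymp H_{\kappa(\cM)}(P)^{1/2}T_P^{r/2}$. We take $H_\n=H_{\kappa(\cM^\n)}$.

For $\cM=\cA$ we compute directly, using the basis $1,e_1,e_2,e_3$. Evaluation at $(s_0,t_0)$ maps $\cA_m(\ZZ)$ onto $\ZZ^4$. Its four coordinate functionals are orthogonal, of lengths $\asymp T_P^m,T_P^{m-1},T_P^{m-2},T_P^{m-2}$. The Pl\"ucker vector $(w,Mw)$ of \eqref{eq:skew} is primitive. Also $(Mw)_1\ll T_P^2H_S(P)$ and $(Mw)_2,(Mw)_3\ll T_PH_S(P)$. So the covolume is $\asymp T_P^{2m-2}H_S(P)$. Here $r=4m-3$, and \eqref{eq:height} gives $H_{\kappa(\cA)}(P)\asymp H(x)$.

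It remains to prove that $\kappa(\cM^\n)+\kappa(\cM^{\n+\one})=2\kappa(\cA)$. Choose a non-zero nilpotent rational section $\nu$ of $\cJ$. Left multiplication by $\nu$ gives a generic isomorphism from $\cQ\otimes_\cA\cM$ to $\cJ\otimes_\cA\cM$. The divisor of its determinant has class $-\kappa(\cM)-2F$. This divisor is additive in $\cM$. It depends only on the isomorphism classes of $\cM$ over the completed local rings of $\PP^1$. Finally, $\cM^\n\oplus\cM^{\n+\one}$ is isomorphic to $\cA^2$ over each such ring. This is clear except at a split $\theta$. There, writing $V=O_\theta^2$, we have $\cB_\theta\cong V^2$, $\Pi\cB_\theta\cong(\Pi V)^2$ and $\cA_\theta\cong\Pi V\oplus V$.
\end{proof}

\section{The non-split case}\label{sec:nonsplit}

In this section we assume that some $\theta$ is not split, so that the generic fibre of $\cB$ is a division algebra. The singular fibres of $\pi$ map to ten conics in $X$, which contribute $O(B)$ to $N(B)$. We therefore count points $P\notin E$ in smooth fibres, with $H(x)\le B$. Let $N_0$ be a large integer.

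\subsection{A short vector}
Let $\lambda(m)$ be the least norm of a non-zero $a\in\Lambda(\one,m)$. It is non-increasing in $m$, since we may multiply by $s$. For any such $a$, the form $\Nrd a$ is non-zero, has bounded denominator, and is divisible by $D_P$. Hence $|a|^2\gg T_P$. By \eqref{eq:height} we have $H_\one(P)\ll B^C$. Minkowski's theorem and Lemma \ref{lem:covol} now give
\[
T_P\ll\lambda(m)^2\ll T_PB^{C/m}\qquad(N_0\le m\le(c+6)N_0).
\]
Consider the values $m=N_0+i(c+5)$ with $0\le i<N_0$. By the pigeonhole principle, one of them satisfies
\[
\lambda(m)\ll\eta\,\lambda(m+c+5),\qquad\eta=B^{C/N_0^2}.
\]

Take a vector of norm $\lambda(m)$ in $\Lambda(\one,m)$. Divide it by a primitive form, of the largest degree for which the quotient stays in $J_P\cM^\one$. We obtain $a\in\Lambda(\one,m')$, with $0\le m'\le m$ and $|a|\ll\lambda(m)$. Put $A=|a|^2/T_P$, so that
\begin{equation}\label{eq:A}
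1\ll A\ll B^{C/N_0}.
\end{equation}
For any $\n$, multiplication by $\Delta$ maps $\Lambda(\n,m'+c)$ into $\Lambda(\one,m'+c+5)$. Consequently
\begin{equation}\label{eq:min}
|j|\gg|a|/\eta\qquad\text{for all non-zero }j\in\Lambda(\n,m'+c).
\end{equation}

\subsection{The linked ideal}
At each $\theta$ there is $o_\theta\in\{1,2\}$ with $a\in\Pi^{o_\theta}\cB_\theta\setminus\Pi^{o_\theta+1}\cB_\theta$. Put $n_\theta=o_\theta$ if $\theta$ is not split, and $n_\theta=o_\theta-1$ if it is split. Then $a\in J_P\cM^\n$. So $\Nrd a$ is a rational multiple of $D_P\Delta_\n D$, for a primitive form $D$ of degree
\[
k=2m'-1-\deg\Delta_\n.
\]
Its height $T=|D|$ satisfies $T\ll A$. Define
\[
J=\frac{\bar a\,J_P\cM^\n}{D_P\Delta_\n}.
\]

\begin{lemma}\label{lem:link}
The form $D$ is coprime to $\delta$, and $J$ is a $D$-ideal of $\cB$. The pair $(\n,J)$ determines $P$.
\end{lemma}

\begin{proof}
At a closed point $\fp$ write $J_P\cM^\n=\beta\cB_\fp$, taking $\beta=\Pi^{n_\theta}$ if $\fp=\theta$. Then $\Nrd\beta$ is a local equation for $D_P\Delta_\n$. Write $a=\beta h$, so that $J$ is locally $\bar h\cB_\fp$. By construction, $h$ is a unit at each non-split $\theta$. At every other point, $\cB_\fp$ is Azumaya and $h$ is not divisible by a uniformiser. If $h$ is not a unit there, then $\cB_\fp\cong M_2(O_\fp)$ and $\bar h$ has elementary divisors $1,D$. This proves the first assertion.

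Suppose that $P'$ and $a'$ give the same $\n$ and $J$. Then $a$ and $a'$ have the same degree, and we put $y=a'a^{-1}$. Locally $a'=\beta'h'$, where $h'=gh$ with $g\in\cB_\fp^\times$. Thus $y=\beta'g\beta^{-1}$, and $yJ_P=J_{P'}$ away from $\Delta=0$.

At a point $\theta$ we have $g\in\cA_\theta^\times$. This is clear if $\theta$ is not split. If $\theta$ is split, then $h$ and $h'$ lie in $\Pi\cB_\theta\setminus\varpi\cB_\theta$. Modulo $\varpi$, both have as image the line spanned by $\binom10$, so $g$ preserves that line, as required. It follows that $y\in\cA_\theta^\times$, and so $yJ_P=J_{P'}$ everywhere.

By \eqref{eq:J1}, $y$ is a constant multiple of $D_{P'}/D_P$. Since $J_P$ is nowhere divisible by a uniformiser, $y$ has no pole. So $y$ is constant, $J_P=J_{P'}$, and $P=P'$.
\end{proof}

\begin{lemma}\label{lem:Z}
If $k\ge1$, then $Z(J)\ll B^{1+C/N_0}T^{-2k}$.
\end{lemma}

\begin{proof}
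Let $r$ be the rank of $\Lambda(\n,m'+c)$. Then $|r-2k|\le C$ and $r\le CN_0$. Choose a basis $j_1,\dots,j_r$ of this lattice with $\prod|j_i|$ comparable to the covolume. The elements $z_i=\bar aj_i/(D_P\Delta_\n)$ form a basis of $J_{k+c}$. By the Gauss--Gelfond estimate they have bounded denominators, and
\[
|z_i|\ll|a||j_i|/T_P=A|j_i|/|a|.
\]
Clear the denominators, and select $2k$ of them which give a basis modulo $D\cB_c$. By \eqref{eq:min} and $T\ll A$, each quantity $(A/T)\eta|j_i|/|a|$ is $\gg1$. So Lemma \ref{lem:covol} gives
\[
Z(J)\ll\prod_{i=1}^r\frac{A\eta|j_i|}{T|a|}\ll\eta^rH_\n(P)^{1/2}A^{r/2}T^{-r}.
\]
The lattice $\Lambda(\n+\one,m'+c)$ has rank $r-10$. Applying \eqref{eq:min}, Minkowski's theorem and Lemma \ref{lem:covol} to it, we find that
\[
A^{(r-10)/2}\ll\eta^rH_{\n+\one}(P)^{1/2}.
\]
Hence $Z(J)\ll\eta^{2r}A^5H(x)T^{-r}$. Since $\eta^{2r}\le B^{C/N_0}$ and $T\ll A$, the lemma follows from \eqref{eq:A}.
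\end{proof}

\subsection{Final count}
By Lemma \ref{lem:link}, there are $O(1)$ points with $k=0$. For $k\ge1$ there are $O(T^k)$ forms of height $T$. Theorem \ref{thm:ideals} and Lemmas \ref{lem:link} and \ref{lem:Z} bound the number of remaining points by
\[
\ll(\log B)^{O(1)}\sum_{k\le CN_0}\ \sum_{T\ll B^{C/N_0}}T^k\cdot B^{1+C/N_0}T^{-2k}\cdot T^{k+C}\ll B^{1+C'/N_0}.
\]
Here $C'$ depends only on $X$. Taking $N_0>C'/\ve$ proves Theorem \ref{thm:main} in this case.

\section{The split case and proof of Theorem \ref{thm:main}}\label{sec:split}

We now assume that every $\theta$ is split. It suffices to count the points $x\in U(\QQ)$ with $B/2<H(x)\le B$.

\subsection{Choosing a contraction}
The conics on $X_{\overline\QQ}$ form ten pencils, in five pairs whose classes add up to $-K_X$. The two components of a singular fibre of $\pi$ come from the two pencils of one pair. Each line of $X$ selects one pencil from every pair, namely the one with which it has intersection number $1$. The sixteen selections so obtained are those which differ from a given one in an even number of places. Since five is odd, exactly one of any selection and its opposite comes from a line.

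By our assumption, no Galois automorphism interchanges the members of a pair. Let $\nu$ be a Galois orbit of pairs, of size $f_\nu$. There are two Galois stable selections over $\nu$. The heights attached to the sums of their classes have product $\asymp B^{f_\nu}$ at $x$. In each orbit choose the selection with the smaller height. The resulting selection or its opposite comes from a line, and that line is defined over $\QQ$. There are $O(1)$ possibilities for it, and we fix one.

Contracting the five lines which meet this line gives $\PP^2_\QQ$. We may assume that the line becomes the conic $y_0y_2=y_1^2$. We may also assume that the five points are $(1:\theta_i:\theta_i^2)$, where the $\theta_i$ are the roots of a monic squarefree $f\in\ZZ[u]$. The pencils selected by the line are the pencils of lines through these points. Write $K=\QQ[u]/(f)=\prod_\nu K_\nu$, and now let $\theta$ denote the class of $u$.

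Let $y\in\ZZ^3$ be a primitive vector representing the image of $x$, and put $h=|y|\ll B^C$. Extend each $|\cdot|_v$ to $\overline\QQ$, and put
\[
\gamma_{v,i}=\frac{\max\{|y_1-\theta_iy_0|_v,|y_2-\theta_iy_1|_v\}}{\|y\|_v},\qquad G_\nu=\prod_v\prod_{i\in\nu}\gamma_{v,i}^{-1},\qquad G=\prod_\nu G_\nu.
\]
The pencils through the points in $\nu$ have height $h^{f_\nu}/G_\nu$, and $B\asymp h^3/G$. Put $V_\nu=G_\nu^2(h/G)^{f_\nu}$. This is $\asymp B^{f_\nu}$ divided by the square of that height. By the choice of the line, one of the following holds:
\[
\text{(I)}\quad V_\nu\gg1\text{ for all }\nu;\qquad\qquad\text{(II)}\quad V_\nu\ll1\text{ for all }\nu.
\]

The five points are distinct. So there are thresholds $c_v\le1$, almost all equal to $1$, such that $\gamma_{v,i}<c_v$ for at most one $i$. If such an $i$ exists, call it $i(v)$ and put $\gamma_v=\gamma_{v,i(v)}$. By uniqueness, $\theta_{i(v)}\in\QQ_v$. Otherwise put $\gamma_v=1$. For all other $i$ we have $\gamma_{v,i}\asymp_v1$. At the cost of a power of $\log B$, we fix $i(\infty)$ and place $h$, $\gamma_\infty$ and the $G_\nu$ in dyadic ranges.

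\subsection{Case (I)}
Let $g=\prod_p\gamma_p^{-1}\in\ZZ$, and let $g_\nu$ be the product over the primes with $i(p)\in\nu$. Then $g\asymp G\gamma_\infty$. Extend $y$ to $(y_0,\dots,y_4)\in\ZZ^5$ so that
\[
y_j\equiv\theta_{i(p)}^jy_0\pmod{\gamma_p^{-1}}\qquad(p\mid g,\ 0\le j\le4).
\]
The admissible $(y_3,y_4)$ form a coset of $g\ZZ^2$. Write $f(u)/(u-\theta)=\sum_ja_j(\theta)u^j$, and put
\[
\zeta=g^{-1}\sum_ja_j(\theta)y_j\in K.
\]
The $a_j(\theta)$ form a basis of $K$, so $\zeta$ determines the point $y$. Let $\zeta_i$ be the conjugates of $\zeta$. We have $\sum_ja_j(\theta_i)\theta_{i'}^j=0$ for $i\ne i'$. Hence $\zeta_i$ is $p$-integral for $i\ne i(p)$, and the denominator ideal of $\zeta$ in $K_\nu$ has norm at most $g_\nu$.

If $i(\infty)$ exists, put $y_j^*=\theta_{i(\infty)}^jy_0$ for $j=3,4$. Otherwise put $y_3^*=y_4^*=0$. Let $\alpha_j=(y_j-y_j^*)/g$, so that $(\alpha_3,\alpha_4)$ runs over a coset of $\ZZ^2$. The same identity gives
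\begin{equation}\label{eq:box}
\zeta_i-\alpha_3a_3(\theta_i)-\alpha_4a_4(\theta_i)\ll r_i\qquad(1\le i\le5),
\end{equation}
where $r_i=h/G$ for $i\ne i(\infty)$ and $r_{i(\infty)}=h/(G\gamma_\infty)$. This remains true if $(\alpha_3,\alpha_4)$ is moved by $O(h/G)$.

Now treat $(\alpha_3,\alpha_4)\in[0,1]^2$ as a variable, and count all the elements $\zeta$ constructed above which satisfy \eqref{eq:box}. Each $y$ contributes $\gg(h/G)^2$ to the integral of this count. On the other hand, two distinct components in $K_\nu$ have a difference of norm $\gg g_\nu^{-2}$. Subdividing the box \eqref{eq:box}, we see that there are
\[
\ll1+g_\nu^2\prod_{i\in\nu}r_i\ll1+V_\nu\ll V_\nu
\]
possible components in $K_\nu$. The number of $y$ is therefore $\ll(G/h)^2\prod_\nu V_\nu=h^3/G\asymp B$.

\subsection{Case (II)}
Let $Q_1,Q_2$ be a reduced basis of the lattice of integer polynomials $q_0+q_1u+q_2u^2$ with $\sum q_jy_j=0$. Place $|Q_1|$ and $|Q_2|$ in dyadic ranges, of sizes $h_1$ and $h_2$ with $h_1h_2\asymp h$. Put
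\[
\ell_\nu=(Q_1(\theta):Q_2(\theta))\in\PP^1(K_\nu).
\]
These points determine $y$. Indeed, if $y'$ gives the same points, then $Q_1Q_2'-Q_2Q_1'$ has degree at most four and five roots, so it vanishes. As $y$ is not on the conic, $Q_1$ and $Q_2$ are coprime binary quadratic forms. So $(Q_1',Q_2')$ is proportional to $(Q_1,Q_2)$.

Put $R_v=\gamma_v\|y\|_v^2/|y_0y_2-y_1^2|_v$. Then $R=\prod_vR_v\asymp h^2/G$. Let $Q^{(v)}$ be $(Q_1,Q_2)$ for finite $v$, and $(Q_1/h_1,Q_2/h_2)$ for $v=\infty$. We claim that $R_v\gg_v1$, and that there is $M_v\in\mathrm{GL}_2(\QQ_v)$ with $\|M_v^{\pm1}\|_v\ll_v1$ such that, for all $i$,
\begin{equation}\label{eq:near}
\|Q^{(v)}(\theta_i)\|_v\asymp_v\gamma_{v,i},\qquad\operatorname{dist}_v\big(Q^{(v)}(\theta_i),M_v(1,\theta_i)\big)\ll_vR_v^{-1}.
\end{equation}
Here $\operatorname{dist}_v$ is the projective distance.

To see this, apply one of three fixed substitutions $u\mapsto1/(u-n)$, with $f(n)\ne0$, so that $|y_0|_v\asymp_v\|y\|_v$. Put $\alpha=y_1/y_0$ and $\beta=(y_0y_2-y_1^2)/y_0^2$. Then $\gamma_{v,i}\asymp_v\max\{|\theta_i-\alpha|_v,|\beta|_v\}$. The pair $(u-\alpha,\ u(u-\alpha)-\beta)$ spans the same space as $Q^{(v)}$, and the change of basis has the required bounds. Its value at $\theta_i$ has norm $\asymp_v\gamma_{v,i}$, and has determinant $\pm\beta$ with $(1,\theta_i)$. The claim follows.

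Place $R_\infty$ in a dyadic range. Divide the points into cells according to the integer $R_0=\prod_p\max\{1,R_p\}$ and the matrices $M_v$, taken modulo scalars and up to errors $\ll_vR_v^{-1}$. Since $\mathrm{PGL}_2$ has dimension three, there are $\ll(R/R_\infty)^4R_\infty^3\ll R^4$ cells.

Let $y$ and $y'$ lie in one cell, and put $W=Q_1Q_2'-Q_2Q_1'$. By \eqref{eq:near},
\[
|W(\theta_i)|_v\ll_v\|y\|_v\,\gamma_{v,i}\gamma_{v,i}'/R_v.
\]
The product of the right-hand sides over all $v$ and all $i\in\nu$ is $\asymp h^{f_\nu}G_\nu^{-2}R^{-f_\nu}\asymp V_\nu^{-1}$.

Choose a prime ideal $\fp\nmid R_0$ of $K_\nu$ with norm $\asymp B^\ve/V_\nu$. This is possible for large $B$, because $V_\nu\ll1$ and $R_0$ has $O(\log B)$ prime factors. If $\ell_\nu\equiv\ell_\nu'\pmod\fp$, then the product above improves by the norm of $\fp$. The product formula then forces $\ell_\nu=\ell_\nu'$. So each cell contains $O(B^\ve/V_\nu)$ values of $\ell_\nu$. The number of $y$ is therefore
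\[
\ll B^{5\ve}R^4\prod_\nu V_\nu^{-1}\asymp B^{5\ve}\,\frac{h^8}{G^4}\cdot\frac{G^3}{h^5}\asymp B^{1+5\ve}.
\]
Together with Case (I) and Section \ref{sec:nonsplit}, this proves Theorem \ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:cubic}}

Contracting the rational line gives a smooth quartic del Pezzo surface $X$, and we are in the setting of Section \ref{sec:back}. A point $P$ outside the lines of $S$ lies in a smooth fibre and maps into $U$. Suppose that $H_S(P)\le B$. If $T_P\ge B^{2/3}$, then $H(x)\ll B^{4/3}$ by \eqref{eq:height}. Theorem \ref{thm:main} shows that there are $O(B^{4/3+\ve})$ such points.

For $T_P<B^{2/3}$ we use a bound of Browning and Heath-Brown \cite[Cor.~2]{BHB}. Consider an integral ternary quadratic form with determinant $\Delta\ne0$, whose $2\times2$ minors have greatest common divisor $\Delta_0$. The number of its primitive zeros with $|w_i|\le B_i$ is
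\[
\ll|\Delta|^\ve\big(1+(B_1B_2B_3)^{1/3}\Delta_0^{1/2}|\Delta|^{-1/3}\big).
\]
For our fibres $\Delta_0\ll1$, since $M$ has rank at least two at every point of $\PP^1$. The fibres with $T/2<T_P\le T$ therefore contribute
\[
\ll B^\ve\Big(T^2+BT^{-1/3}\sum_{(s_0,t_0)}|\Delta(s_0,t_0)|^{-1/3}\Big).
\]
If $|\Delta(s_0,t_0)|\le Z$, then $(s_0:t_0)$ lies within $O(Z/T^5)$ of a root of $\Delta$. Distinct rational points of height at most $T$ are $\gg T^{-2}$ apart, so there are $O(1+Z/T^3)$ such pairs. Summing over dyadic $Z$ with $1\le Z\ll T^5$ shows that the last sum is $O(T^{1/3})$. The contribution is thus $O(B^\ve(T^2+B))$. Summing over dyadic $T\ll B^{2/3}$ completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{BM} V. Batyrev and Yu. Manin, Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques, \emph{Math. Ann.} 286 (1990), 27--43.
\bibitem{BB} R. de la Bret\`eche and T. Browning, Manin's conjecture for quartic del Pezzo surfaces with a conic fibration, \emph{Duke Math. J.} 160 (2011), 1--69.
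\bibitem{BHB} T. Browning and D. R. Heath-Brown, Counting rational points on hypersurfaces, \emph{J. reine angew. Math.} 584 (2005), 83--115.
\bibitem{BS} T. Browning and E. Sofos, Counting rational points on quartic del Pezzo surfaces with a rational conic, \emph{Math. Ann.} 373 (2019), 977--1016.
\bibitem{BSJ} T. Browning and M. Swarbrick Jones, Counting rational points on del Pezzo surfaces with a conic bundle structure, arXiv:1311.1665.
\bibitem{Ca} C. Casagrande, Rank 2 quasiparabolic vector bundles on $\PP^1$ and the variety of linear subspaces contained in two odd-dimensional quadrics, arXiv:1410.3087.
\bibitem{DLTT} R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, Homological stability and Manin's conjecture, preprint (2025).
\bibitem{Do} S. Donaldson, Polynomial invariants for smooth four-manifolds, \emph{Topology} 29 (1990), 257--315.
\bibitem{GH} J. Glas and L. Hochfilzer, Rational points on del Pezzo surfaces of low degree, arXiv:2401.04759.
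\bibitem{HB} D. R. Heath-Brown, The density of rational points on cubic surfaces, \emph{Acta Arith.} 79 (1997), 17--30.
\bibitem{KY} W. Kim and K. Yeon, On systems of quadratic forms in many variables, arXiv:2611.40098.
\bibitem{LRV} J. Li, S. L. Rydin Myerson and P. Vishe, A two-dimensional delta symbol method and its application to pairs of quadratic forms, arXiv:2411.11355.
\bibitem{Mu} R. Munshi, Pairs of quadrics in 11 variables, \emph{Compos. Math.} 151 (2015), 1189--1214.
\bibitem{LG} \emph{On the linear growth conjecture for del Pezzo fibrations}, preprint, arXiv:2612.11080.
\bibitem{S1} P. Salberger, Uniform bounds for rational points on cubic hypersurfaces, in \emph{Arithmetic and Geometry}, LMS Lecture Note Ser. 420, Cambridge, 2015.
\bibitem{S2} P. Salberger, Counting rational points on projective varieties, \emph{Proc. Lond. Math. Soc.} 126 (2023), 1092--1133.
\bibitem{SS} P. Salberger and A. Skorobogatov, Weak approximation for surfaces defined by two quadratic forms, \emph{Duke Math. J.} 63 (1991), 517--536.
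\bibitem{Ta} J. Tate, Fourier analysis in number fields and Hecke's zeta-functions, in \emph{Algebraic Number Theory} (Cassels and Fr\"ohlich, eds.), Academic Press, 1967.
\bibitem{V} P. Vishe, Rational points on complete intersections over $\mathbb F_q(t)$, \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem{Y} Z. Yun, Orbital integrals and Dedekind zeta functions, in \emph{The Legacy of Srinivasa Ramanujan}, Ramanujan Math. Soc., 2013.
\end{thebibliography}
\end{document}
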